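# Jantzen's conjecture for Weyl modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jantzen's conjecture predicts how the Jantzen filtrations of Weyl modules in adjacent alcoves are related. Its companion statements are that the layers are semisimple and are counted by inverse Kazhdan–Lusztig polynomials. For every root system and all large $p$, we prove these statements for all restricted weights. We also prove them for all but $O(p^{r-1})$ of the $p^r$ alcoves in the lowest $p^2$-alcove, where $r$ is the rank. The exceptions are real: for $SL_4$ the conjecture fails in the lowest $p^2$-alcove for every prime $p\ge5$, and the bound $O(p^{r-1})$ is sharp in type $A_r$, $r\ge3$. For quantum groups at roots of unity we prove the conjecture in all types, with no exceptional alcoves.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group of rank $r$ and Coxeter number $h$, over an algebraically closed field $k$ of characteristic $p>h$. A Weyl module has a Jantzen filtration $\Delta(\lambda)=J^0\supset J^1\supset\cdots$. Here $J^n$ is the reduction modulo $p$ of the set of integral vectors whose contravariant pairing with every integral vector is divisible by $p^n$.

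Fang, Lim and Tan [FLT] start from the problem of relating these filtrations for different weights. The first conjecture they cite on it is Jantzen's, recorded by Andersen in 1983 [An]. That conjecture is the subject of this paper.

### The conjecture

Let $Q$ be the root lattice. The affine Weyl group $W_a=W\ltimes Q$ acts by $t_\nu w\cdot\lambda=w(\lambda+\rho)-\rho+p\nu$. The set $W^+=\{x: x\cdot0\text{ is dominant}\}$ indexes the dominant alcoves and does not depend on $p$. We give it the Bruhat order, and write $\Delta_x=\Delta(x\cdot0)$ and $L_x=L(x\cdot0)$.

Define the parabolic Kazhdan–Lusztig polynomials $m_{z,y}$ and their inverses $d_{x,y}$ by
$$m_{z,y}(q)=q^{\ell(y)-\ell(z)}P_{w_0z,w_0y}(q^{-2}),\qquad \sum_y d_{x,y}(q)\,m_{z,y}(-q)=\delta_{x,z}.$$
If $q^n$ occurs in $d_{x,y}$, then $n\le\ell(x)-\ell(y)$ and $n\equiv\ell(x)-\ell(y)\pmod 2$. *Lusztig's formula* for $y$ is the identity $\operatorname{ch}L_y=\sum_z m_{z,y}(-1)\operatorname{ch}\Delta_z$.

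As for Verma modules [GJ, BB], the conjecture has several forms.

* **(J1)** If $s$ is a simple reflection and $x<xs$ lie in $W^+$, a nonzero map $\varphi:\Delta_x\to\Delta_{xs}$ satisfies $\varphi(J^n\Delta_x)=\varphi(\Delta_x)\cap J^{n+1}\Delta_{xs}$ for all $n$.
* **(J2)** The layers $J^n\Delta_x/J^{n+1}\Delta_x$ are semisimple.
* **(J3)** $\sum_n[J^n\Delta_x/J^{n+1}\Delta_x:L_y]\,q^n=d_{x,y}(q)$ for all $y$.
* **(J4)** $J^n\Delta_x=\operatorname{rad}^n\Delta_x$ for all $n$.

Our positive results prove all four forms, and our counterexamples violate all four.

Let $\alpha_0^\vee$ be the highest coroot. The natural range of the conjecture is the *lowest $p^2$-alcove*, given by $\langle x\cdot0+\rho,\alpha_0^\vee\rangle<p^2$. It contains $p^r$ alcoves, and beyond it (J3) fails already for $SL_2$. The slightly smaller *Jantzen region* is given by $\langle x\cdot0+\rho,\alpha_0^\vee\rangle\le p(p-h+2)$.

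### Previous results

In characteristic zero, Beilinson and Bernstein [BB] proved the conjecture for Verma modules. Williamson [W1], building on work of Soergel and Kübel, gave an algebraic proof. He also showed that the statement can fail for $\mathfrak{sl}_4$ if one deforms in a non-dominant direction.

Shan [Sh] proved (J3) for quantum groups of type $A$. Parshall and Scott [PS] constructed explicit semisimple series of quantum Weyl modules from radical series. For the Jantzen filtration of a quantum Weyl module, semisimplicity of the layers is described as expected but not known in the recent paper [BF].

In characteristic $p$, the sum formula [Ja, II.8.19] determines $\sum_{n>0}\operatorname{ch}J^n$, but not the individual layers. The comparison theorem of [FLT] gives linear maps between the filtrations of $\Delta(\lambda)$ and $\Delta(\lambda+\mu)$ under a splitting hypothesis.

At $q=1$, (J3) becomes Lusztig's formula. That formula holds in the Jantzen region for large $p$ [AJS], but can fail for $p>h$ [W2]. These failures concern only finitely many primes for each root system.

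### New results

**Theorem A.** *Fix a root system and a finite set $\Gamma\subset W^+$. For all sufficiently large $p$, statements (J1)–(J4) hold on $\Gamma$.*

*In particular, if $p$ exceeds a bound depending only on the root system, then every Weyl module with restricted highest weight, regular or singular, has semisimple Jantzen layers, with multiplicities given by the $d_{x,y}(q)$.*

**Theorem B.** *There is a constant $C$, depending only on the root system, with the following property. For every $p>h$, statements (J1)–(J4) hold in the lowest $p^2$-alcove after removing at most $Cp^{r-1}$ of its $p^r$ alcoves.*

**Theorem C.** *For $SL_4$ and every prime $p\ge5$, each of (J1)–(J4) fails in the lowest $p^2$-alcove. For $p\ge11$ each fails in the Jantzen region. For $SL_{r+1}$ with $r\ge3$, the number of failing alcoves has order exactly $p^{r-1}$ as $p\to\infty$.*

**Theorem D.** *Let $U_\zeta$ be Lusztig's quantum group at a complex root of unity of order as in [ABG]: odd, greater than $h$, and prime to $3$ in type $G_2$. Then (J1)–(J4) hold for its Weyl modules on all of $W^+$.*

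Thus Jantzen's conjecture is strictly stronger than Lusztig's, and no lower bound on $p$ makes it true throughout the Jantzen region. We do not make the bound in Theorem A explicit.

The proof compares two deformations of one Koszul algebra. The first is the lift of $G$ to the Witt vectors. The second comes from monodromic sheaves on the affine Grassmannian. Each degenerates to a graded deformation, which decides whether the conjecture holds. We show that the nontrivial graded deformation is unique up to scale. This transfers the theorem of Beilinson and Bernstein to mixed characteristic.

The link between graded deformations and the centre of the Koszul dual comes from [BG, BLPPW]. The idea of looking for a counterexample in $SL_4$ comes from the example in [W1].

### Two standard facts

**Lemma 1.1.** *Let $\lambda$ be dominant and $p$-regular, and let $\mu$ lie in the upper closure of its alcove. Then the translation functor $T$ from $\lambda$ to $\mu$ satisfies $TJ^n\Delta(\lambda)=J^n\Delta(\mu)$.*

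*Proof.* The functor $T$ is defined and exact over the Witt vectors of $k$. It takes the integral Weyl and dual Weyl modules for $\lambda$ to those for $\mu$. Since $TL(\lambda)=L(\mu)\ne0$ [Ja, II.7.15], it takes the canonical map between them to a unit multiple of the canonical map. ∎

So the four statements depend only on the alcove, and (J2) and (J3) pass to singular weights. The restricted weights lie in the upper closures of a finite set of alcoves independent of $p$. Hence the second part of Theorem A follows from the first.

We also use the following consequence of the presentation of finite-dimensional modules in characteristic zero.

**(V)** If $\beta=\sum n_i\alpha_i$ and $n_i\le\langle\lambda,\alpha_i^\vee\rangle$ for all $i$, then $u\mapsto uv_\lambda$ identifies $(U^-_{\mathbb Z})_{-\beta}$ with $\Delta_{\mathbb Z}(\lambda)_{\lambda-\beta}$.

## 2. Deformations of quadratic algebras

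Let $\mathcal O$ be a complete discrete valuation ring with uniformiser $\varpi$, fraction field $K$ and algebraically closed residue field $\Bbbk$. Let $A$ be a basic quasi-hereditary $\Bbbk$-algebra whose weight poset has a largest element $x$. Write $e_y,\Delta_y,\nabla_y$ for its primitive idempotents and its standard and costandard modules. Put $e=e_x$. Then $\Delta_x=Ae$ and $eAe=\Bbbk e$.

**Definition 2.1.** A *deformation* of $A$ consists of:

* an $\mathcal O$-algebra $\tilde A$, finite as a module, with $\tilde A/\varpi\tilde A=A$;
* $\mathcal O$-free $\tilde A$-modules $\tilde\Delta_y,\tilde\nabla_y$ lifting $\Delta_y,\nabla_y$;
* maps $\phi_y:\tilde\Delta_y\to\tilde\nabla_y$ that are nonzero modulo $\varpi$ and invertible over $K$.

Its Jantzen filtration $J^n\Delta_y$ is the image of $\phi_y^{-1}(\varpi^n\tilde\nabla_y)$ in $\Delta_y$.

Our algebras $\tilde A$ will arise as follows. Let $\tilde{\mathcal C}$ be an $\mathcal O$-linear abelian category in which every object has finite length and is killed by a power of $\varpi$. Suppose that the objects killed by $\varpi$ form $A$-mod. By Gabriel's theorem [Ga, Ch. IV], $\tilde{\mathcal C}$ is the category of finite length modules over a basic pseudocompact $\mathcal O$-algebra $\tilde A$. We have $\tilde A/\varpi\tilde A\cong A$, so $\tilde A$ is finite over $\mathcal O$ by the topological Nakayama lemma.

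Given a deformation, lift the $e_y$ to orthogonal idempotents of $\tilde A$. Let $v_y$ generate the rank one module $e_y\tilde\Delta_y$. By Nakayama's lemma, $v_y$ generates $\tilde\Delta_y$, and the dual of $\tilde\nabla_y$ is generated by its $e_y$-component. Hence
$$\phi_y(v)\in\varpi^n\tilde\nabla_y\iff e_y\tilde Av\subset\varpi^n\mathcal Ov_y.\tag{2.1}$$

**Lemma 2.2.** *The algebra $\tilde A$ is free over $\mathcal O$. Moreover $\tilde\Delta_x\cong\tilde Ae$ and $e\tilde Ae=\mathcal Oe$.*

*Proof.* By (2.1), every nonzero submodule of $K\tilde\Delta_y$ contains $v_y$. So these modules are simple, with endomorphism ring $K$. They are pairwise non-isomorphic, because $y$ is the largest $z$ with $e_z\tilde\Delta_y\ne0$. Therefore
$$\dim_K K\otimes\tilde A\ \ge\ \sum_y(\dim\Delta_y)^2=\sum_y\dim\Delta_y\dim\nabla_y=\dim A.$$
This proves freeness. The other claims follow by comparing ranks. ∎

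Now assume that $A$ is quadratic. Thus $A=T_S(V)/(R)$, where $S=\bigoplus_y\Bbbk e_y$ and $R\subset V\otimes_SV$. Its quadratic dual has
$$A^!_1=V^*,\qquad A^!_2=R^*,\qquad A^!_3=(R\otimes V\cap V\otimes R)^*.$$
We identify $S$-bimodule maps $c:R\to S$ with elements of $\bigoplus_ye_yA^!_2e_y$. For such a map, define the graded algebra
$$A_c=T_S(V)[t]\big/\big(f-t\,c(f):f\in R\big),\qquad\deg t=2.$$

Choose bases of the spaces $e_yVe_z$ and lift them to $e_y\tilde Ae_z$. Call their products *paths*. Let $P_m\subset\tilde A$ be the $\mathcal O$-span of the paths of length $m$, with $P_0=\bigoplus\mathcal Oe_y$. Put
$$F^n=\sum_{2j+m\ge n}\varpi^jP_m.$$
This is a multiplicative filtration, and $F^0=\tilde A$ by Nakayama's lemma.

**Proposition 2.3.** *There is a central element $c\in A^!_2$ such that $\operatorname{gr}_F\tilde A\cong A_c$, with $t$ the symbol of $\varpi$. The algebra $A_c$ is free over $\Bbbk[t]$. If $J^1\Delta_y\ne J^2\Delta_y$ for some $y$, then $c\ne0$.*

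We call $c$ the *class* of the deformation.

*Proof.* Let $f$ run through bases of the spaces $e_yRe_z$. A lift of $f$ to $e_yP_2e_z$ equals $\varpi a$ for some $a\in e_y\tilde Ae_z$. Let $c(f)\in S$ be the degree zero component of $a\bmod\varpi$. Then $f=t\,c(f)$ in $\operatorname{gr}_F\tilde A$. We obtain a surjection $A_c\to\operatorname{gr}_F\tilde A$.

Choose paths $b_i$, of lengths $n_i$, forming a basis of $A$. They form an $\mathcal O$-basis of $\tilde A$ by Lemma 2.2. They generate $A_c$ over $\Bbbk[t]$, since $A_c/tA_c=A$. Let
$$F'^n=\sum_{2j+n_i\ge n}\mathcal O\varpi^jb_i.$$
The surjection gives $F^n=F'^n+F^{n+1}$, and so $F^n=F'^n+F^N$ for all $N\ge n$. All sufficiently long paths lie in $\varpi\tilde A$. Hence $F^N\subset\varpi^n\tilde A\subset F'^n$ for large $N$, and
$$F^n=F'^n.\tag{2.2}$$
It follows that the elements $t^jb_i$ are linearly independent in $\operatorname{gr}_F\tilde A$. This proves both the isomorphism and the freeness.

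For $w\in R\otimes V\cap V\otimes R$, we have $t(c\otimes1)(w)=w=t(1\otimes c)(w)$ in $A_c$. Cancelling $t$ shows that $c$ commutes with $A^!_1$. So $c$ is central.

Finally suppose that $J^1\Delta_y\ne J^2\Delta_y$. Since $e_yJ^1\Delta_y=0$, (2.1) gives $z\ne y$, $b\in e_z\tilde Ae_y$ and $a\in e_y\tilde Ae_z$ with $abv_y=\varpi v_y$. Put $I=\sum_{u\not\le y}e_y\tilde Ae_u\tilde Ae_y$. Then $I$ kills $v_y$. Also $e_y\tilde Ae_y=\mathcal Oe_y+I$, because this holds modulo $\varpi$. Thus $ab-\varpi e_y\in I$, and so
$$\varpi e_y\in\sum_{u\ne y}e_y\tilde Ae_u\tilde Ae_y\subset P_2+F^3.$$
Therefore $te_y$ lies in the image of $V\otimes V$ in $A_c$. This is impossible if $c=0$, since then $A_c=A[t]$. ∎

Assume further that $\dim eA_n=\dim A_ne$ for all $n$. Call $c$ *Lefschetz* if the multiplication pairings
$$(eA_c)_n\times(A_ce)_n\longrightarrow(eA_ce)_{2n}\cong\Bbbk\tag{2.3}$$
are perfect for all $n$ up to the top degree of $Ae$. Rescaling $t$ shows that this property is unchanged when $c$ is multiplied by a nonzero scalar.

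**Proposition 2.4.** *For a deformation with class $c$, the following are equivalent.*

1. *The class $c$ is Lefschetz.*
2. *$J^n\Delta_x=A_{\ge n}e$ for all $n$.*
3. *$\dim J^n\Delta_x/J^{n+1}\Delta_x=\dim A_ne$ for all $n$.*

*Proof.* Choose path bases $a_i$ of $e\tilde A$ and $b_i$ of $\tilde Ae$, with common lengths $n_1\le n_2\le\cdots$. Write $a_ib_j=H_{ij}e$. By (2.1), the matrix $H$ defines the Jantzen filtration of $\Delta_x$.

Adjoin $\tau=\varpi^{1/2}$ to $\mathcal O$. This does not change the filtration defined by powers of $\varpi$. Since $a_ib_j\in F^{n_i+n_j}$, (2.2) shows that
$$H=DMD,\qquad D=\operatorname{diag}(\tau^{n_i}),$$
with $M$ integral. Let $\bar M=M\bmod\tau$. Then $\bar M_{ij}=0$ if $n_i+n_j$ is odd. Otherwise $a_ib_j=\bar M_{ij}t^{(n_i+n_j)/2}e$ in $A_c$.

Let $\bar M_{\le n}$ be the submatrix on the indices with $n_i\le n$. It is the direct sum of the matrices of (2.3) in degrees $n$ and $n-1$. So (1) says that every $\bar M_{\le n}$ is invertible.

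Assume (1), and group the indices into blocks by the value of $n_i$. Gaussian elimination gives $M=LCU$ over $\mathcal O[\tau]$. Here $C$ is block diagonal and invertible, and $L,U$ are block lower and upper unitriangular. Then
$$H=(DLD^{-1})\,(DCD)\,(D^{-1}UD).$$
The two outer factors are integral and congruent to $1$ modulo $\tau$. The block of $DCD$ in degree $n$ is $\varpi^n$ times an invertible matrix. This proves (2), and (2) clearly implies (3).

Assume (3), so that the elementary divisors of $H$ are the $\varpi^{n_i}$. Let $m=\#\{i:n_i\le n\}$. Some $m\times m$ minor of $H$ has $\varpi$-valuation $n_1+\dots+n_m$. Since $H=DMD$, every minor other than the leading one has larger valuation. Hence $\det\bar M_{\le n}\ne0$. ∎

## 3. The affine Grassmannian

Let $\mathrm{Gr}$ be the neutral component of the affine Grassmannian of the complex Langlands dual group. Its Iwahori orbits $X_y\cong\mathbb C^{\ell(y)}$ are indexed by $y\in W^+$. Write $j_y$ for their inclusions. Fix $x\ne1$ in $W^+$ and put $X=\overline{X_x}$.

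The only element of $W^+$ of length one is the affine simple reflection $s_0$, and $\overline{X_{s_0}}=\mathbb P^1$. Let $\eta\in H^2(\mathrm{Gr},\mathbb Z)$ be the ample class of degree one on this line.

In this section $\Bbbk$ is $k$ or $\mathbb C$.

### 3.1. Parity sheaves

Let $\mathcal E_y$, for $y\le x$, be the indecomposable self-dual parity complexes with coefficients in $\Bbbk$ [JMW]. Put
$$E=\bigoplus_{y,z\le x}\operatorname{Hom}^\bullet(\mathcal E_y,\mathcal E_z),\qquad \mathrm{st}_z(\mathcal F)=\sum_n\dim\mathcal H^{-\ell(z)-n}(\mathcal F)_z\;q^n.$$
Cup product with $\eta$ is a central element of $E_2$.

We use the following fact [JMW, §2]. If $\mathcal F$ is a parity complex or the constant sheaf on $X$, and $\mathcal F'$ is a parity complex, then filtering $X$ by closed unions of cells gives a filtration of $\operatorname{Hom}^\bullet(\mathcal F,\mathcal F')$ with quotients $\operatorname{Hom}^\bullet(j_u^*\mathcal F,j_u^!\mathcal F')$. In particular,
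$$\sum_n\dim\operatorname{Hom}^n(\mathcal E_y,\mathcal E_z)\,q^n=\sum_u\mathrm{st}_u(\mathcal E_y)\,\mathrm{st}_u(\mathcal E_z).\tag{3.1}$$

Call $\Bbbk$ *$x$-admissible* if $\mathrm{st}_z(\mathcal E_y)=m_{z,y}$ for all $z,y\le x$. The field $\mathbb C$ is admissible, and there $\mathcal E_y=\mathrm{IC}_y$ [KL].

Choose $\Lambda=\mathbb Z[1/N]$ so that the stalks and costalks of the finitely many complexes $\mathrm{IC}_y(\Lambda)$, $y\le x$, are torsion-free. These are then parity complexes, and they specialise to the $\mathcal E_y$. So $k$ is admissible whenever $p\nmid N$. By the same filtration, their graded endomorphism algebra $E_\Lambda$ is free over $\Lambda$ and specialises to $E$.

### 3.2. Koszulity

For $\Bbbk=k$, let $A$ be the basic algebra of the category of finite-dimensional $G$-modules with composition factors among the $L_y$, $y\le x$. For $\Bbbk=\mathbb C$, let $A$ be the basic algebra of the category of perverse sheaves on $X$ constructible along the cells. Both are quasi-hereditary.

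We recall two results of Achar and Riche. Let $\{1\}$ denote the shift of parity complexes.

* The bounded homotopy category of parity complexes is the derived category of a graded highest weight category of *mixed perverse sheaves*, with twist $\langle1\rangle=\{-1\}[1]$ [AR1, §3].
* For $p>h$ there is an exact functor $\Phi$ from mixed perverse sheaves on $\mathrm{Gr}$ to the principal block of $G$. It takes simple, standard and costandard objects to the corresponding $G$-modules, and induces isomorphisms $\bigoplus_n\operatorname{Ext}^i(\mathcal F,\mathcal F'\langle n\rangle)\cong\operatorname{Ext}^i_G(\Phi\mathcal F,\Phi\mathcal F')$ [AR2, §1.5].

The next lemma is a consequence of this theory. A criterion of the same kind as part (b) is in [AR2].

**Lemma 3.1.**

*(a) If $\Bbbk$ is $x$-admissible, then $A$ is Koszul with quadratic dual $E$, and*
$$\sum_n\dim(e_yA_ne_x)\,q^n=\sum_n\dim(e_xA_ne_y)\,q^n=d_{x,y}(q).\tag{3.2}$$

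*(b) If Lusztig's formula holds for all $y\le x$, then $k$ is $x$-admissible.*

*Proof.* (a) Over $\mathbb C$, Koszulity with Ext-algebra $E$ is [BGS, §§3.3, 4.4].

Over $k$, adjunction shows that $\operatorname{Hom}(\mathcal E_y,\nabla_z^{\rm mix}\langle-n\rangle[i])$ vanishes unless $n=i$. In that case its dimension is the coefficient of $q^i$ in $\mathrm{st}_z(\mathcal E_y)$. The dual statement holds for standard objects. Hence $\mathcal E_y$ is mixed perverse if all its stalk polynomials lie in $\mathbb N[q]$. It is simple if those with $z<y$ lie in $q\mathbb N[q]$, as they do here.

The functor $\Phi$ takes the indecomposable projective mixed perverse sheaves on $X$ to the indecomposable projective $A$-modules. So $A$ is graded, and its graded modules are the mixed perverse sheaves on $X$. The group $\operatorname{Ext}^i(\mathcal E_y,\mathcal E_z\langle-n\rangle)$ vanishes for $n\ne i$, and equals $\operatorname{Hom}^i(\mathcal E_y,\mathcal E_z)$ for $n=i$. Thus $A$ is Koszul with Ext-algebra $E$.

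In both cases the Hilbert matrix of $A$ is inverse to that of $E$ at $-q$ [BGS, 2.11.1]. By (3.1), its $(y,y')$ entry is $\sum_{z\le x}d_{z,y}d_{z,y'}$. Taking $y'=x$ gives (3.2).

(b) We show by induction on $y$ that $\mathcal E_y$ has the right stalks. Write $y=y's>y'$. Then $\mathcal E_y$ is a summand of the convolution of $\mathcal E_{y'}$ with the parity complex of $s$. By the Kazhdan–Lusztig multiplication rule, the character of this convolution is an $\mathbb N$-combination of Kazhdan–Lusztig elements. The character of any parity complex is an $\mathbb N[q^{\pm1}]$-combination of them [JW]. Hence
$$\mathrm{st}_u(\mathcal E_y)=m_{u,y}+\sum_{z<y}a_zm_{u,z},\qquad a_z\in\mathbb N.$$
So $\mathcal E_y$ is mixed perverse. Lusztig's formula gives $\operatorname{ch}\Phi\mathcal E_y=\operatorname{ch}L_y+\sum a_z\operatorname{ch}L_z$.

For $z<y$ the object $\mathcal E_z$ is simple. By (3.1), both $\operatorname{Hom}(\mathcal E_z,\mathcal E_y)$ and $\operatorname{Hom}(\mathcal E_y,\mathcal E_z)$ have dimension $a_z$. All composites $\mathcal E_z\to\mathcal E_y\to\mathcal E_z$ vanish, because $\mathcal E_y$ is indecomposable. Hence $\mathcal E_z$ occurs at least $2a_z$ times in $\mathcal E_y$. Therefore $2a_z\le a_z$, and $a_z=0$. ∎

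### 3.3. Uniqueness of the graded deformation

**Proposition 3.2.** *If $\Bbbk$ is $x$-admissible, the centre of $E$ in degree two is $\Bbbk\eta$.*

*Proof.* Let $c=(c_y)$ be central, with $c_y\in\operatorname{Hom}^2(\mathcal E_y,\mathcal E_y)$. We have $c_1=0$ and $\operatorname{Hom}^2(\mathcal E_{s_0},\mathcal E_{s_0})=H^2(\mathbb P^1)$. After subtracting a multiple of $\eta$, we may assume $c_{s_0}=0$. Let $\ell(z)\ge2$ and suppose $c_y=0$ for all $y<z$. We show that $c_z=0$.

The hypercohomology $H=H^\bullet(X,\mathcal E_z)$ is filtered with quotients $H^\bullet(j_y^!\mathcal E_z)$, $y\le z$. The last quotient, for $y=z$, is one-dimensional and lies in degree $-\ell(z)$. By admissibility, the others lie in degrees $>-\ell(z)$. Likewise each $H^{-\ell(y)}(X,\mathcal E_y)$ is spanned by a class $1_y$ that restricts to a generator on $X_y$.

For $y<z$, the restriction map
$$\operatorname{Hom}^\bullet(\mathcal E_y,\mathcal E_z)\to\operatorname{Hom}^\bullet(j_y^*\mathcal E_y,j_y^!\mathcal E_z)$$
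is onto by §3.1. Its target is $H^\bullet(j_y^!\mathcal E_z)$, up to a shift. If $g$ lies in its source, then $g(1_y)$ is supported on $\overline{X_y}$, and its image in $H^\bullet(j_y^!\mathcal E_z)$ is the restriction of $g$. So the classes $g(1_y)$ with $y<z$ span $H^{>-\ell(z)}$. Since $c_zg=gc_y=0$, the operator $c_z$ kills $H^{>-\ell(z)}$.

The same argument applies to the Verdier dual of $c$. Transposing, we see that $c_zH\subset H^{\ell(z)}$. But $c_z$ has degree $2$, and $2<2\ell(z)$. So $c_z$ acts as zero on $H$. Hypercohomology is faithful on parity complexes on Kac–Moody flag varieties, over any field [ARd, §4]. Hence $c_z=0$. ∎

### 3.4. The ample class is Lefschetz

Let $\mathcal K_n$ be the rank $n$ local system on $\mathbb C^\times$ whose monodromy is a unipotent Jordan block. We use the following result [BB, §§4.2, 5.1], transferred to the classical topology by [BBD, §6].

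> Let $f$ be a regular function on a variety, $j$ the inclusion of $\{f\ne0\}$, and $\mathcal M$ a pure perverse sheaf of weight $w$ on that open set. The cokernels of the maps $j_!(\mathcal M\otimes f^*\mathcal K_n)\to j_*(\mathcal M\otimes f^*\mathcal K_n)$ have bounded length. The Jantzen filtration on $j_!\mathcal M$ defined by these maps is the weight filtration: $J^i=W_{w-i}$.

**Proposition 3.3.** *The class $\eta$ is Lefschetz over $\mathbb C$, and over $k$ for all sufficiently large $p$.*

*Proof.* First let $\Bbbk=\mathbb C$. Embed $X$ in the projective space of an integrable highest weight module. Let $\pi:\tilde X\to X$ be the punctured affine cone. Let $\tilde{\mathcal C}$ be the category of perverse sheaves on $\tilde X$ with composition factors among the $\pi^*\mathrm{IC}_y[1]$.

The logarithm $\varpi$ of the monodromy along the fibres of $\pi$ makes $\tilde{\mathcal C}$ linear over $\mathcal O=\mathbb C[[\varpi]]$. The objects killed by $\varpi$ are those pulled back from $X$ [BR, §2.3]. As in §2, we obtain an algebra $\tilde A$ with $\tilde A/\varpi\tilde A=A$.

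On $\pi^{-1}(\overline{X_y})$, the extremal weight coordinate $f_y$ has non-vanishing locus $\pi^{-1}(X_y)$. Extend $f_y^*\mathcal K_n[\ell(y)+1]$ from this locus by $!$ and by $*$. Both extensions are exact, because the inclusion is affine. So the resulting modules are free over $\mathcal O/\varpi^n$, and their inverse limits are $\mathcal O$-free lifts of $\Delta_y$ and $\nabla_y$. By the quoted result, the natural map between these lifts is invertible over $K$. This is a deformation of $A$, and its Jantzen filtration on $\Delta_x$ is the weight filtration.

Pointwise purity [KL] gives $[\mathrm{IC}_y]=\sum_zm_{z,y}(-q)[\Delta_z]$ in the mixed Grothendieck group, where $q$ lowers the weight by one. So the multiplicities in the weight filtration of $\Delta_x$ are given by the $d_{x,y}(q)$. By (3.2) and Proposition 2.4, the class $c$ of the deformation is Lefschetz.

Since $J^1\Delta_x/J^2\Delta_x\cong A_1e\ne0$, Proposition 2.3 gives $c\ne0$. By Proposition 3.2, $c$ is a nonzero multiple of $\eta$. So $\eta$ is Lefschetz over $\mathbb C$.

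The algebra $A_\eta$ is presented entirely in terms of $E_1$, $E_2$, the multiplication $E_1\otimes E_1\to E_2$, and $\eta$. The same presentation applied to $E_\Lambda$ defines a $\Lambda$-form compatible with base change. Only the pairings (2.3) with $n\le\ell(x)$ matter, and they involve finitely many finitely generated $\Lambda$-modules. Enlarge $N$ so that these modules are free. The relevant determinants are nonzero over $\mathbb C$, so they become units after enlarging $N$ once more. ∎

## 4. Proofs of Theorems A and D

**Theorem 4.1.** *Let $p>h$, and suppose that $k$ is $x$-admissible. For $x\ne1$, the following are equivalent:*

* *(J3) holds for $x$;*
* *(J4) holds for $x$;*
* *the class $\eta$ is Lefschetz over $k$.*

*These conditions imply (J2) for $x$. If (J4) also holds for an element $y=xs<x$ of $W^+$, then (J1) holds for $\Delta_y\to\Delta_x$.*

*Proof.* Let $\mathcal O$ be the ring of Witt vectors of $k$, with $\varpi=p$. Let $\tilde{\mathcal C}$ be the category of finite length $G_{\mathcal O}$-modules with composition factors among the $L_y$, $y\le x$. Together with the integral Weyl and dual Weyl modules, it gives a deformation of $A$. Its Jantzen filtration is the usual one.

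A single hyperplane, at height $p$, separates $s_0\cdot0$ from $0$. The sum formula therefore gives $J^1\Delta_{s_0}=L(0)$ and $J^2\Delta_{s_0}=0$. By Propositions 2.3 and 3.2, the class of the deformation is a nonzero multiple of $\eta$.

Since $A$ is generated in degrees $0$ and $1$, we have $\operatorname{rad}^n\Delta_x=A_{\ge n}e$. So (J4) is condition (2) of Proposition 2.4. By (3.2), condition (2) implies (J3), and (J3) implies condition (3). This proves the equivalences. Clearly (J4) implies (J2).

Now let $y=xs<x$. The module $\Delta_y$ is a graded quotient of $Ae_y$, so its radical filtration is its grading filtration. Since $d_{x,y}=q$, the space $e_y\Delta_x$ lies in degree one. Thus any map $\varphi:\Delta_y\to\Delta_x$ is homogeneous of degree one. It follows that
$$\varphi\big((\Delta_y)_{\ge n}\big)=\varphi(\Delta_y)\cap(\Delta_x)_{\ge n+1},$$
which is (J1). ∎

**Proof of Theorem A.** The case $x=1$ is trivial. For each other $x\in\Gamma$ and large $p$, the field $k$ is $x$-admissible by §3.1, and $\eta$ is Lefschetz by Proposition 3.3. Apply Theorem 4.1. ∎

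**Proof of Theorem D.** By [ABG, §9.10], the block of the trivial $U_\zeta$-module is equivalent to the category of Iwahori-constructible perverse $\mathbb C$-sheaves on $\mathrm{Gr}$, with $L_y$ corresponding to $\mathrm{IC}_y$.

The quantum group over $\mathcal O=\mathbb C[[v-\zeta]]$ therefore gives a deformation of the complex algebra $A$ of §3.2. Its filtration is the quantum Jantzen filtration. The quantum sum formula [AK] gives $J^1\Delta_{s_0}\ne J^2\Delta_{s_0}$. So the proof of Theorem 4.1 applies unchanged. By Proposition 3.3, $\eta$ is Lefschetz over $\mathbb C$ for every $x$. ∎

## 5. Proof of Theorem B

The lowest $p^2$-alcove grows with $p$, so Theorem A does not apply to it directly. We show that (J3) is controlled by polynomials modulo $p$ of bounded degree. Theorem A, applied to a fixed grid, then shows that these polynomials are nonzero.

"Bounded" means bounded in terms of the root system alone. By enlarging $C$, we may assume that $p$ is large. In particular, Lusztig's formula holds in the Jantzen region [AJS]. That region is a Bruhat ideal, so Lemma 3.1(b) and Theorem 4.1 apply throughout it. It therefore suffices to bound the number of alcoves that lie outside the region or violate (J3).

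### Step 1. Periodicity

Fix $w\in W$, and consider $x=t_\nu w$ with $\nu\in Q$. Put $\nu_i=\langle\nu,\alpha_i^\vee\rangle$ and $\lambda=x\cdot0$.

The polynomials $d_{x,y}$ are translation invariant away from the walls of the dominant chamber ([Lu]; [So, §§4–5]). Precisely, there are a constant $B$, a finite set $Z\subset W_a$ and nonzero polynomials $d_z$ for $z\in Z$, with the following property. If all $\nu_i\ge B$, then $t_\nu Z\subset W^+$, we have $d_{x,t_\nu z}=d_z$ for $z\in Z$, and all other $d_{x,y}$ vanish.

Write $z\cdot0=\kappa_z+p\gamma_z$ with $\kappa_z$ restricted. The weight $\gamma_z$ is independent of $p$. Put $\beta_z=w\cdot0-z\cdot0$. Enlarge $B$, independently of $p$, so that for all $z,z'\in Z$ and all $i$,
$$\operatorname{ht}\beta_z\le(B-1)p,\qquad B+\langle\gamma_{z'},\alpha_i^\vee\rangle\ge|\operatorname{ht}(\gamma_{z'}-\gamma_z)|.\tag{5.1}$$

Call $\nu$ *deep* if all $\nu_i\ge B$ and $\langle\nu,\alpha_0^\vee\rangle\le p-h+1$. Then $x$ lies in the Jantzen region. The remaining $\nu$ that occur in the lowest $p^2$-alcove lie on boundedly many hyperplanes, so there are $O(p^{r-1})$ of them. From now on $\nu$ is deep.

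### Step 2. Restriction to $G_1T$

Let $\mu_z=t_\nu z\cdot0=\lambda-\beta_z$. Let $\hat L(\mu_z)$ be the simple $G_1T$-module with this highest weight.

Steinberg's theorem gives $L(\mu_{z'})=L(\kappa_{z'})\otimes L(\nu+\gamma_{z'})^{[1]}$. Since $\mu_{z'}$ lies in the Jantzen region, $\nu+\gamma_{z'}$ lies in the closure of the lowest alcove. So $L(\nu+\gamma_{z'})$ is a Weyl module. By (V) and (5.1),
$$[L(\mu_{z'}):\hat L(\mu_z)]=K_{z',z}:=\delta_{\kappa_{z'},\kappa_z}\,\mathcal P(\gamma_{z'}-\gamma_z),$$
where $\mathcal P$ is Kostant's partition function. The matrix $(K_{z',z})$ is unitriangular and independent of $\nu$.

By Lusztig's formula, the composition factors of $\Delta_x$ are the $L(\mu_z)$, with multiplicities $d_z(1)$. Hence (J3) for $x$ is equivalent to the identities
$$\sum_n[J^n\Delta_x/J^{n+1}\Delta_x:\hat L(\mu_z)]\,q^n=\sum_{z'}d_{z'}(q)K_{z',z}\qquad(z\in Z).\tag{5.2}$$
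These identities hold at $q=1$.

Fix $z$, and abbreviate $\mu=\mu_z$ and $\beta=\beta_z$. Write the right side of (5.2) as $q^{n_1}+\dots+q^{n_m}$ with $n_1\le\dots\le n_m$. Put $s_j=n_1+\dots+n_j$ and $s=s_m+1$. The numbers $m$ and $s$ are bounded and independent of $\nu$.

### Step 3. Reduction to minors of bounded size

On $G_1T$-modules, the functor $M\mapsto M_\mu$ is represented by the projective module $u(\mathfrak g)\otimes_{u(\mathfrak t)}k_\mu$. The projective cover of $\hat L(\mu)$ is a summand of this module. So there is a weight zero element $\epsilon\in u(\mathfrak n^-)u(\mathfrak n^+)$ that acts on every $M_\mu$ as an idempotent of rank $[M:\hat L(\mu)]$. Tensoring with the character $p\nu$ does not change the $\mathfrak g$-action, so the same $\epsilon$ works for all $\nu$.

Lift the PBW coefficients of $\epsilon$ to the Witt ring $\mathcal O$. The lift acts on the $\mu$-weight spaces of the integral Weyl and dual Weyl modules. It commutes with the canonical map $\phi$, and it is idempotent modulo $p$.

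Choose polynomials $\psi_n\in\mathbb Z[Y]$ congruent to $0$ modulo $Y^n$ and to $1$ modulo $(Y-1)^n$. The operators $\psi_n(\epsilon)$ converge to an idempotent $\hat\epsilon$ commuting with $\phi$, and $\hat\epsilon\equiv\psi_s(\epsilon)\pmod{p^s}$.

The number of elementary divisors of $\phi\hat\epsilon$ equal to $p^n$ is the rank of $\epsilon$ on $(J^n\Delta_x/J^{n+1}\Delta_x)_\mu$. This is the coefficient of $q^n$ on the left side of (5.2). There are $m$ nonzero elementary divisors in all. Therefore (5.2) for $z$ is equivalent to the following condition.

> $(*)$ For $1\le j\le m$, the least valuation of a $j\times j$ minor of $\phi\,\psi_s(\epsilon)$ equals $s_j$.

### Step 4. The minors have bounded degree

By (V) and (5.1), the integral $\mu$-weight space is identified with $(U^-_{\mathcal O})_{-\beta}$ for every deep $\nu$. Use a fixed basis of $(U^-_{\mathbb Z})_{-\beta}$, together with its dual basis.

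The entries of $\phi$ are integer-valued polynomials in $\lambda$ of degree at most $\operatorname{ht}\beta$. So are the entries of each PBW monomial in $\epsilon$, since its positive part acts as zero unless it has weight at most $\beta$. Hence the entries of $\phi$ and $\epsilon$ are $\mathcal O$-combinations of products
$$\prod_i\binom{a_i+p\nu_i}{k_i},\qquad\sum_ik_i\le Bp<p^2,$$
where $a_i=\langle w\cdot0,\alpha_i^\vee\rangle$.

For $n<p^2$, the factorial $n!$ has valuation $\lfloor n/p\rfloor$. At least $\lfloor n/p\rfloor$ of the $n$ linear factors in the numerator of $\binom{a+pY}{n}$ have the form $p(Y+b)$. Cancel that many factors $p$. Every other linear factor lies in $\mathbb Z[pY]$. So the binomial lies in $\mathbb Z_{(p)}[Y]$, and modulo $p^s$ it has degree less than $\lfloor n/p\rfloor+s$.

Consequently, modulo $p^s$, the entries of $\phi$ and $\epsilon$ are polynomials in $\nu_1,\dots,\nu_r$ of degree at most $B+rs$. Modulo $p^s$, every minor in $(*)$ is then a polynomial of degree at most
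$$D=m(1+\deg\psi_s)(B+rs).$$
The size of the matrices grows with $p$, but $D$ is bounded. Replace $D$ by an upper bound that is independent of $p$ and $z$.

### Step 5. Interpolation

Let $g$ be the index of $Q$ in the weight lattice. Consider the grid
$$\Omega=\{\nu:\ \nu_i\in\{gB,\,g(B+1),\dots,g(B+D)\}\text{ for all }i\}\subset Q.$$
It is finite and independent of $p$. For large $p$ its points are deep, and the differences of distinct coordinate values are units in $\mathcal O$. By Theorem A, condition $(*)$ holds at every point of $\Omega$.

Thus each $j\times j$ minor vanishes modulo $p^{s_j}$ on $\Omega$. By Lagrange interpolation, all its coefficients are divisible by $p^{s_j}$. Also by $(*)$, some $j\times j$ minor, divided by $p^{s_j}$, reduces to a nonzero polynomial $F_{z,j}\in k[\nu_1,\dots,\nu_r]$ of degree at most $D$.

Let $F=\prod_{z,j}F_{z,j}$. This is a nonzero polynomial of bounded degree, and (J3) holds for every deep $\nu$ with $F(\nu)\ne0$. Distinct deep weights have distinct reductions in $\mathbb F_p^r$. By the Schwartz–Zippel bound, $F$ has at most $(\deg F)\,p^{r-1}$ zeros there. Summing over $w\in W$ proves Theorem B. ∎

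## 6. Proof of Theorem C

This section does not use §§2–5. Let $G=SL_4$ and $p\ge5$. Choose a weight $\nu=(\nu_1,\nu_2,\nu_3)$, in fundamental weight coordinates, with
$$\nu_i\ge1,\qquad\nu_1+2\nu_2+\nu_3=p.\tag{6.1}$$
Such weights exist for every $p\ge5$. For $p\ge11$ we can also take $\nu_2\ge3$.

### A $4\times4$ Gram matrix

Let $\theta=\alpha_1+\alpha_2+\alpha_3$, and put
$$\sigma=(a,b,c)=(p\nu_1-1,\ p\nu_2,\ p\nu_3-1).$$

**Lemma 6.1.** *The contravariant form on $\Delta_{\mathbb Z_p}(\sigma)_{\sigma-\theta}$ has elementary divisors $1,1,p^2,p^2$.*

*Proof.* Let $f_i$ be the negative Chevalley generators, and let $v$ be the highest weight vector. By (V), the weight space has basis
$$u_1=f_1f_2f_3v,\quad u_2=f_3f_2f_1v,\quad u_3=f_2f_1f_3v,\quad u_4=f_1f_3f_2v.$$
The Chevalley relations give the Gram matrix
$$\begin{pmatrix}
(a+1)(b+1)c&abc&a(b+1)c&(a+1)bc\\
abc&a(b+1)(c+1)&a(b+1)c&ab(c+1)\\
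a(b+1)c&a(b+1)c&a(b+2)c&abc\\
(a+1)bc&ab(c+1)&abc&(a+1)b(c+1)
\end{pmatrix}.$$
Its determinant is the Shapovalov determinant
$$a^2c^2\,b\,(a+b+1)(b+c+1)(a+b+c+2)=p^4a^2c^2\,\nu_2(\nu_1+\nu_2)(\nu_2+\nu_3)(\nu_1+\nu_2+\nu_3).$$
By (6.1), this has valuation exactly $4$.

Modulo $p$, the form on $\langle u_1,u_3\rangle$ has matrix $\left(\begin{smallmatrix}0&1\\1&2\end{smallmatrix}\right)$. So this sublattice is unimodular. The vectors $u=u_1-u_2$ and $u_4$ pair into $p\mathbb Z_p$ with every vector. Modulo $p^2$, we have
$$(u,u_4)\equiv(u_4,u_4)\equiv0,\qquad(u,u)\equiv-p(\nu_1+2\nu_2+\nu_3)\equiv0.$$
Projecting $u$ and $u_4$ to the orthogonal complement of $\langle u_1,u_3\rangle$ changes these three pairings by multiples of $p^2$. So the form on that complement is divisible by $p^2$. Its determinant has valuation $4$, so both its elementary divisors are $p^2$. ∎

### Passage to regular weights

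In the coordinates $\varepsilon_1,\dots,\varepsilon_4$, we have $\rho=(3,2,1,0)$. Consider its permutations
$$\rho_0=(2,3,0,1),\quad\rho_1=(1,3,0,2),\quad\rho_2=(1,2,0,3),\quad\rho_3=(0,2,1,3),$$
and put $\lambda_i=p\nu+\rho_i-\rho$.

These weights are dominant and $p$-regular. They satisfy $\langle\lambda_i+\rho,\theta^\vee\rangle\le p(p-\nu_2)+1$. So they lie in the lowest $p^2$-alcove, and in the Jantzen region if $\nu_2\ge3$.

Each $\rho_i$ arises from $\rho_{i-1}$ by exchanging two consecutive values, and this exchange subtracts a positive root. So $\lambda_i<\lambda_{i-1}$ lie in adjacent alcoves. By [Ja, II.7.19] there are nonzero maps
$$\Delta(\lambda_3)\xrightarrow{\varphi_3}\Delta(\lambda_2)\xrightarrow{\varphi_2}\Delta(\lambda_1)\xrightarrow{\varphi_1}\Delta(\lambda_0).$$

**The composite is nonzero.** We have $\lambda_0-\lambda_3=2\alpha_1+3\alpha_2+2\alpha_3$, and all these coefficients are less than $p$. So each $\varphi_i$ sends the highest weight vector to $g_iv_{\lambda_{i-1}}$, for a nonzero element $g_i$ of the ordinary enveloping algebra $U(\mathfrak n^-_k)$. This algebra is a domain, so $g_3g_2g_1\ne0$. In fundamental weight coordinates, $\lambda_0=(p\nu_1-2,\ p\nu_2+2,\ p\nu_3-2)$. Hence (V) applies, and $g_3g_2g_1v_{\lambda_0}\ne0$.

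Let $I$ be the image of the composite. It has $L(\lambda_3)$ as a quotient.

**The factor $L(\lambda_3)$ occurs only in layer $2$ of $\Delta(\lambda_0)$.** In $\varepsilon$-coordinates,
$$\sigma+\rho=p\nu+(1,1,0,0),\qquad\sigma-\theta+\rho=p\nu+(0,1,0,1).$$
These two vectors arise from $\rho_0$ and $\rho_3$ by replacing the values $0,1$ with $0$ and the values $2,3$ with $1$. In both $\rho_0$ and $\rho_3$, the value $0$ precedes $1$ and the value $2$ precedes $3$. So $\sigma$ and $\sigma-\theta$ lie in the upper closures of the alcoves of $\lambda_0$ and $\lambda_3$ respectively. Lemma 1.1 and [Ja, II.7.15] give
$$[J^n\Delta(\lambda_0)/J^{n+1}\Delta(\lambda_0):L(\lambda_3)]=[J^n\Delta(\sigma)/J^{n+1}\Delta(\sigma):L(\sigma-\theta)].$$
By Lemma 6.1, the right side vanishes unless $n\in\{0,2\}$. It also vanishes for $n=0$, since the top layer is $L(\sigma)$. This proves the claim. In particular,
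$$I\not\subset J^3\Delta(\lambda_0).\tag{6.2}$$

### Failure of the four statements

* If each $\varphi_i$ satisfied even the inclusions $\varphi_i(J^n)\subset J^{n+1}$, then $I\subset J^3\Delta(\lambda_0)$. This contradicts (6.2), so **(J1) fails**.
* Each $\varphi_i$ maps into the radical, so $I\subset\operatorname{rad}^3\Delta(\lambda_0)$. Semisimple layers would force $\operatorname{rad}^3\Delta(\lambda_0)\subset J^3\Delta(\lambda_0)$. So **(J2) and (J4) fail**.
* The alcoves of $\lambda_0$ and $\lambda_3$ have lengths differing by $3$. The corresponding polynomial $d_{x,y}$ therefore contains only odd powers of $q$. But $L(\lambda_3)$ occurs in layer $2$, so **(J3) fails**.

For example, take $p=5$ and $\nu=(1,1,2)$. Then the Weyl module $\Delta(3,7,8)$ for $SL_4$ has a Jantzen layer that is not semisimple.

### Higher rank

Let $G=SL_{r+1}$ with $r\ge3$. Write $\rho_i=w_i\rho$ with $w_i\in S_4\subset S_{r+1}$, and put $\lambda_i=p\nu+w_i\cdot0$. Choose $\nu$ so that all $\nu_j\ge1$, the first three coordinates satisfy (6.1), and $\sum_j\nu_j<p$. The weights $\lambda_i$ then lie in the lowest $p^2$-alcove.

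Truncate to the weights in $\lambda_0-\mathbb N\{\alpha_1,\alpha_2,\alpha_3\}$. This operation is exact and respects the contravariant forms. It takes Weyl and simple modules with highest weights in that set to the corresponding modules for the Levi subgroup of type $A_3$ [Ja, II.5.21]. So each of the four failures persists.

The number of such $\nu$ is at least a positive constant times $p^{r-1}$ for large $p$, and they give distinct alcoves. Theorem B supplies the matching upper bound. ∎

**Remark.** The linear form $\nu_1+2\nu_2+\nu_3$ is positive on every regular dominant weight. So it is nonzero modulo $p$ for fixed $\nu$ and large $p$, in agreement with Theorem A. The counterexamples exist because the lowest $p^2$-alcove is large enough for this form to reach the value $p$.
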